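# The local oracle complexity of typical nonsmooth minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near a typical minimizer, a nonsmooth function is smooth along a hidden manifold and grows sharply away from it. We study the number of first-order oracle calls needed to reach accuracy ε in this setting. The dimension-free deterministic complexity is Θ(log(1/ε)·log log(1/ε)). This improves the O(log³(1/ε)) bound of Davis and Jiang and shows that no deterministic method converges linearly at a dimension-free rate. In fixed dimension d, we give a first-order method that converges superlinearly with every oracle call counted. On generic semialgebraic functions it uses O(d² log log(1/ε)) calls.

## 1. Introduction

Let f: ℝ^d → ℝ be locally Lipschitz. An oracle call at x returns f(x) and one arbitrary Clarke subgradient g(x) ∈ ∂f(x). Logarithms are to base 2, ε ≤ 1/4, and

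$$\ell=\log(1/\varepsilon).$$

At a nondegenerate minimizer of a smooth function, gradient descent converges linearly at a dimension-free rate, and quasi-Newton methods converge superlinearly. We determine whether these two rates can be attained for typical nonsmooth functions.

### 1.1 Previous results

**Linear convergence.** The best dimension-free bound for typical functions is O(ℓ³), due to Davis and Jiang [DJ]. It becomes O(ℓ²) if suitable step sizes are supplied. Related growth conditions are studied in [KL, LP]. Linear rates are known for convex functions at a cost growing with d [NY], and for functions with finitely many smooth pieces at a cost growing with the number of pieces [HL, ZS, LZ]. These results leave open whether a dimension-free O(ℓ) bound holds.

**Superlinear convergence.** This is a long-standing goal of black-box nonsmooth optimization; see [MS12] for its history and [GU] for its present state.

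- The VU-algorithm [MS05] is superlinear in its serious steps, with no bound on the calls between them.
- SuperPolyak [CD] needs a sharp minimum and the optimal value.
- The methods of Lewis and Wylie [LW] and Gebken and Ulbrich [GU] are superlinear in oracle calls for finite maxima of smooth functions. Under quadratic growth they need second derivatives.

### 1.2 The function class

Let x\* be a local minimizer lying on a C³ manifold M, with f|_M of class C³. Let P be the nearest-point projection onto M, and put n(x) = x − Px. For y ∈ M, let Π_y and Π_y^⊥ be the tangent and normal projectors, and let G(y) be the Riemannian gradient of f|_M. Let H be the Riemannian Hessian at x\*, extended by zero on the normal space.

For K ≥ 2, write f ∈ 𝒞(K) if the following hold on the ball B = B(x\*, 1/K), for all x ∈ B, g ∈ ∂f(x) and y ∈ M ∩ B.

- **(A1)** P is single-valued and C¹, and f, DP and G are K-Lipschitz.
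- **(A2)** The eigenvalues of H on the tangent space lie in [1/K, K], and |G(y) − H(y − x\*)| ≤ K|y − x\*|².
- **(A3)** ⟨g, n(x)⟩ ≥ |n(x)|/K.
- **(A4)** |Π_{Px} g − G(Px)| ≤ K|n(x)|^{1/2}.

For superlinear convergence we also assume the following, for some nondecreasing ω with ω(0+) = 0.

- **(A5)** |f(x) − f(Px) − ⟨g, n(x)⟩| ≤ ω(|x − x\*|)·|n(x)|.

Section 6 shows that (A1)–(A4) cover the whole class of [DJ]. It also shows that all five conditions hold for generic semialgebraic functions and for nondegenerate partly smooth convex functions. The algorithms do not know M, its dimension, ω or f(x\*).

### 1.3 New results

Call x an *ε-solution* if |x − x\*| ≤ ε and f(x) − f(x\*) ≤ ε.

**Theorem 1.** For each K there are constants r₀, C > 0 and a deterministic algorithm with the following property. For every d and every f ∈ 𝒞(K), if started within r₀ of x\*, it finds an ε-solution in at most Cℓ log ℓ calls.

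**Theorem 2.** There are absolute constants K₀, c > 0 with the following property. Fix r > 0, let ε be sufficiently small, and let d ≥ ℓ³. For every deterministic algorithm making at most cℓ log ℓ calls, there are a convex semialgebraic f ∈ 𝒞(K₀) and an oracle for f such that:

- x\* is within r of the starting point;
- the output x satisfies f(x) − f(x\*) > ε.

Moreover, f is 1-strongly convex on the unit ball about the starting point, M is affine, f|_M is quadratic on that ball, and (A4) holds with exponent 1.

The hard functions therefore lie in the class of [DJ] with absolute constants. So the complexity is Θ(ℓ log ℓ) for that class too.

**Theorem 3.** Let f ∈ 𝒞(K) satisfy (A5). There is r₁ = r₁(K,d,ω) > 0 such that a deterministic algorithm, given K, a radius r ≤ r₁ and a point within r of x\*, finds an ε-solution in o(ℓ) calls. That is, it converges R-superlinearly in the number of oracle calls.

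If ω(t) = O(t^γ) with 0 < γ ≤ 1, it uses at most Cγ⁻¹d² log ℓ calls, where C is absolute.

Section 4.3 removes the need to know K and r, and makes the methods global for convex f. We work in exact arithmetic. We do not prove a lower bound for randomized algorithms, or optimality of the bound in Theorem 3.

### 1.4 The idea

We start from the stratified gradient sampling of Leygonie, Carrière, Lacombe and Oudot [LCLO]. They observe that a few gradients, chosen according to the stratification, determine the first-order behaviour of f on a ball, up to an error controlled by its radius. They sample once in each nearby stratum, using an oracle that knows the strata.

We apply this principle at the hidden stratum M and choose the samples adaptively. This recovers the gradient along M, with a precision set by the sampling radius. Obtaining b bits costs O(b) calls in any dimension. In fixed dimension, a pair of samples for each normal direction replaces the sample in each stratum, and the cost drops to o(b). Newton's method then gives both upper bounds. The lower bound shows that, in high dimension, each of about log ℓ precision scales must be paid for separately.

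## 2. Reduction to probes

In Sections 2 and 3, implied constants and smallness thresholds depend only on K.

Since DP(y) = Π_y on M, condition (A1) gives, near x\*,

$$P(x+h)=Px+\Pi_{Px}h+O(|h|^2+|h|\,|n(x)|). \tag{1}$$

Equivalently, n(x+h) = n(x) + Π_{Px}^⊥ h, with the same error. By (A1) and (A4), for y ∈ M and z near x\*,

$$|\Pi_y g-G(y)|=O(|z-y|^{1/2})\qquad(g\in\partial f(z)). \tag{2}$$

Put A = H + Π_{x\*}^⊥. This matrix is symmetric, with spectrum in [1/K, K].

A *probe* takes a point x and a small radius r ≥ |x − x\*|. It returns a vector Probe(x,r) within r^{4/3} of A(x − x\*).

To implement a probe, it suffices to compute x′ and p such that, for some y ∈ M,

$$|y-Px|+|x'-y|+|p-G(y)|=O(r^{3/2}). \tag{3}$$

Indeed, (1) gives Px − x\* = Π_{x\*}(x − x\*) + O(r²). Hence, using (A2),

$$x-x'=\Pi_{x^*}^\perp(x-x^*)+O(r^{3/2}),\qquad p=H(x-x^*)+O(r^{3/2}).$$

For small r we can return p + x − x′.

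**Products with A.** Suppose we know x with |x − x\*| ≤ η. Fix a sufficiently small constant δ₀ ≤ 1/(16K³). Let η^{1/6} ≤ δ ≤ δ₀ and s = δ⁴. For a unit vector w,

$$|s^{-1}\mathrm{Probe}(x+sw,2s)-Aw|\le K\delta^2+3\delta^{4/3}\le\delta. \tag{4}$$

By scaling, one probe computes any product Aw with error at most δ|w|. We call this *precision δ*.

**Newton step.** Let b = Probe(x,η), so |b| ≤ (K+1)η. Suppose we find z with

$$|Az-b|\le\eta^{1/16}|b|. \tag{5}$$

Then, for small η,

$$|x-z-x^*|\le K\big(\eta^{4/3}+(K+1)\eta^{17/16}\big)\le\eta^{21/20}. \tag{6}$$

Both algorithms repeat the update (x,η) ← (x − z, η^{21/20}) until η ≤ ε². We take the initial radius at most K⁻². Then Kη ≤ √η throughout, so the final point is an ε-solution.

## 3. Proof of Theorem 1

### 3.1 A dimension-free probe

**Lemma 4.** A probe of radius r can be implemented with O(log(1/r)) calls.

The first phase below is Goffin's geometric-step method [Go]. The second is a variant of the tangent descent of [DJ].

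*Proof.* Put κ = 1/(2K³) and q = 1 − 1/(8K⁴). If |a| ≤ R, |g| ≤ K and ⟨g,a⟩ ≥ |a|/K − R/(4K), then

$$|a-\kappa Rg|\le\Big(1-\frac1{4K^4}\Big)R. \tag{7}$$

To see this, bound the square of the left side by |a|² − 2κR|a|/K + κR²/K. This is convex in |a|, and its maximum on [0,R] is (1 − 1/(2K⁴))R².

*Phase 1: approach M.* Set x₀ = x, R_i = rq^i and x_{i+1} = x_i − κR_i g(x_i). All iterates stay within O(r) of x\*. By (1),

$$n(x_{i+1})=n(x_i)-\kappa R_i\Pi_{Px_i}^\perp g(x_i)+O(R_i^2)$$

whenever |n(x_i)| ≤ R_i. So (A3) and (7) give |n(x_i)| ≤ R_i for all i, by induction, when r is small.

By (A4), the tangent part of g(x_i) is O(r^{1/2}). Thus |Px_{i+1} − Px_i| = O(R_i r^{1/2}). Stop when R_i ≤ r⁶, call the iterate x′, and put y = Px′. Then |x′ − y| ≤ r⁶ and |y − Px| = O(r^{3/2}).

*Phase 2: sample around M.* Put σ = r³, p₀ = g(x′), and now R_i = Kq^i. While R_i ≥ r², set

$$g_i=g(x'-\sigma p_i),\qquad p_{i+1}=(1-\kappa R_i)p_i+\kappa R_i g_i.$$

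Let a_i = Π_y^⊥ p_i. By (1), n(x′ − σp_i) = −σa_i + O(σ²). So (A3) gives

$$\langle-\Pi_y^\perp g_i,a_i\rangle\ge |a_i|/K-O(\sigma)\ge |a_i|/K-R_i/(4K).$$

Apply (7) to the vectors (1 − κR_i)a_i and −Π_y^⊥ g_i. By induction, |a_i| ≤ R_i.

The final vector p therefore has normal part at most r². It is a convex combination of subgradients taken within O(σ) of y. By (2), its tangent part is G(y) + O(r^{3/2}). This proves (3). Each phase uses O(log(1/r)) calls. ∎

### 3.2 Solving the Newton system

By (4) and Lemma 4, a product at precision δ costs O(log(1/δ)) calls. We use recursive iterative refinement, an idea from variable-precision linear algebra [Ki].

Let τ₀ = 1/4 and τ_{j+1} = 2τ_j², so log(1/τ_j) = 2^j + 1. We construct procedures S_j such that

$$|A\,S_j(b)-b|\le\tau_j|b|\quad\text{for every } b.$$

For S₀, start at z = 0 and repeat z ← z + (b − Az)/K, computing Az at precision δ₀. The true residual ρ = b − Az satisfies |z| ≤ K(|b| + |ρ|). Hence the next residual satisfies

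$$|\rho^+|\le(1-K^{-2})|\rho|+\delta_0|z|\le\Big(1-\frac1{2K^2}\Big)|\rho|+\frac{|b|}{16K^2}.$$

After O(1) steps, |ρ| ≤ |b|/4.

The procedure S_{j+1}(b) has three steps.

1. Compute z₁ = S_j(b).
2. Compute b′ ≈ b − Az₁, using precision δ₀τ_j².
3. Return z₁ + S_j(b′).

Since |z₁| ≤ 2K|b|, the error in b′ is at most τ_j²|b|/2. The final residual is therefore at most

$$\big(\tau_j(\tau_j+\tau_j^2/2)+\tau_j^2/2\big)|b|\le\tau_{j+1}|b|.$$

The costs satisfy W_{j+1} ≤ 2W_j + O(2^j), so W_j = O((j+1)2^j).

To obtain (5), take the least j with τ_j ≤ η^{1/16}. For small η we have τ_j > 2η^{1/8}. Every precision used is then at least δ₀τ_j/2 ≥ η^{1/6}, as (4) requires.

A Newton step thus costs O(log(1/η) log log(1/η)) calls. The numbers log(1/η) grow geometrically up to O(ℓ), so the total is O(ℓ log ℓ). ∎

## 4. Proof of Theorem 3

In this section, constants in error estimates may depend on K and d, and smallness thresholds may also depend on ω. Let m be the codimension of M. For a small probe radius r, put

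$$\chi=\omega(\sqrt r)+\sqrt r,\qquad J(r)=\frac{\log(1/r)}{\log(1/\chi)}\ge2.$$

### 4.1 Sampling in each normal direction

The procedure Sweep(x,σ) builds a basis b₁,…,b_d using 2d calls. For i = 1,…,d it does the following.

1. Choose a unit vector e_i orthogonal to b₁,…,b_{i−1}.
2. Query z_i^± = x ± σe_i, obtaining subgradients g_i^± and affine functions l_i^± = f(z_i^±) + ⟨g_i^±, · − z_i^±⟩.
3. Put a_i = g_i^+ − g_i^−. If a_i has distance at least 1/K from span(b₁,…,b_{i−1}), call i *normal* and set b_i = a_i. Otherwise set b_i = e_i.

Let N be the span of the b_i with i normal. The sweep returns:

- the unique x⁺ ∈ x + N with l_i^+(x⁺) = l_i^−(x⁺) for every normal i;
- the orthogonal projection p of g₁⁺ onto N^⊥.

The sweep is *full* if dim N = m. Solving equations between linearizations is also the basic step of [LW, CD].

**Lemma 5.** There is Λ = Λ(K,d) ≥ 1 such that the following holds for small r. Let |x − x\*| ≤ 3r and 0 < σ ≤ Λr. Put y = Px, ν = |n(x)| and Δ = σ + ν.

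(i) If σ ≥ Λν, the sweep is full.

(ii) If the sweep is full, then

$$|x^+-y|=O(\chi\Delta),\qquad |Px^+-y|=O(\Delta^{3/2}),\qquad |p-G(y)|=O(\Delta^{1/2}).$$

*Proof.* Write Π = Π_y. The matrix (b₁,…,b_d) has columns of norm at most 2K and determinant at least K^{−d} in absolute value. So its inverse has norm O(1).

By (2), |Πa_i| = O(Δ^{1/2}). Every unit vector of N therefore has tangent part O(Δ^{1/2}). In particular, dim N ≤ m.

(i) Put θ = ν/σ + Δ^{1/2}. We show by induction that |Π^⊥e_i| = O(θ) for each index i that is not normal. For j < i,

$$\langle\Pi^\perp e_i,b_j\rangle=\langle e_i,\Pi^\perp b_j\rangle=-\langle e_i,\Pi b_j\rangle=O(\theta).$$

Here we use the third expression if j is normal, and the second with the induction hypothesis otherwise. Hence Π^⊥e_i has projection O(θ) onto span(b₁,…,b_{i−1}). As i is not normal,

$$\langle a_i,\Pi^\perp e_i\rangle\le|\Pi^\perp e_i|/K+O(\theta).$$

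On the other hand, (1) gives n(z_i^±) = σ(±Π^⊥e_i + O(θ)). Adding (A3) at these two points gives

$$\langle a_i,\Pi^\perp e_i\rangle\ge2|\Pi^\perp e_i|/K-O(\theta).$$

This completes the induction.

The constants so far do not depend on Λ. Choose Λ large and then r small, so that θ is small. Then Π is injective on the span of the b_i with i not normal. There are at most d − m such indices, so dim N = m.

(ii) Let Q be the orthogonal projector onto N. Since dim N = m, we have ‖Q − Π^⊥‖ = O(Δ^{1/2}). Together with (2), this proves the estimate for p.

Let z be a sample point, with subgradient g and affine function l, and put y′ = Pz. Since |z − x\*| ≤ √r, condition (A5) gives l(y′) = f(y′) + O(χΔ). By (1), y′ − y has length O(Δ) and normal part O(Δ²). By (2) and Taylor's formula for f∘P,

$$l(y')-l(y)=\langle G(y),y'-y\rangle+O(\Delta^{3/2})=f(y')-f(y)+O(\Delta^{3/2}).$$

Since Δ^{1/2} = O(χ), it follows that l(y) = f(y) + O(χΔ).

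Thus ⟨a_i, x⁺ − y⟩ = O(χΔ) for every normal i, and so Q(x⁺ − y) = O(χΔ). Also

$$(I-Q)(x^+-y)=(I-Q)n(x)=O(\Delta^{3/2}).$$

These give |x⁺ − y| = O(χΔ) and |Π(x⁺ − y)| = O(Δ^{3/2}). Applying (1) at y bounds Px⁺ − y. ∎

### 4.2 A faster probe

**Lemma 6.** A probe of radius r can be implemented with at most C·d·J(r) calls, with C absolute, without knowing ω or m.

*Proof.* First run Sweep(x,Λr). It is full by Lemma 5(i), so it reveals m. Replace x by x⁺, and set ρ = r and β = r². Then repeat the following until ρ ≤ r³.

> Put ρ′ = βρ and run Sweep(x,Λρ′). If it is full and |x⁺ − x| ≤ 2ρ′, *accept*: set (x,ρ) ← (x⁺,ρ′). Otherwise *reject*: set β ← √β.

We claim that, throughout,

- |n(x)| ≤ χ^{1/2}ρ;
- β ≤ χ^{1/4} ≤ 1/2;
- Px is within O(r^{3/2}) of its original position.

These statements imply |x − x\*| ≤ 3r, so Lemma 5 remains applicable. They hold after the first sweep.

In an accepted sweep, Lemma 5(ii) gives ν ≤ 2ρ′ + O(χ)(ρ′ + ν). Hence ν ≤ 3ρ′, and

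$$|n(x^+)|\le|x^+-y|=O(\chi\rho')\le\chi^{1/2}\rho'.$$

The projection moves by O(ρ′^{3/2}). These movements sum to O(r^{3/2}), because β ≤ 1/2.

If β ≥ χ^{1/2}, then ν ≤ ρ′. The sweep is then full, and |x⁺ − x| ≤ ν + O(χρ′) ≤ 2ρ′, so it is accepted. A rejection therefore requires β < χ^{1/2}, and leaves β < χ^{1/4}. This proves the claim.

There are at most 8J(r) + 1 acceptances and at most log(8J(r)) rejections. The last sweep has Δ = O(r³), so its outputs x′ = x⁺ and p satisfy (3). ∎

*Proof of Theorem 3.* At each Newton step, apply (4) with δ = η^{1/6} to the d coordinate vectors. This gives a matrix Â with ‖Â − A‖ ≤ √d·η^{1/6}. For small η, the vector z = Â⁻¹b satisfies (5).

The step uses d + 1 probes, of radii η and 2η^{2/3}. Since χ → 0, we have J(r) = o(log(1/r)). So the step costs o(log(1/η)) calls. Summing over the geometrically growing values of log(1/η) gives o(ℓ).

If ω(t) = O(t^γ), then J(r) ≤ 3/γ for small r. Each step then costs at most Cd²/γ calls, and there are O(log ℓ) steps. ∎

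### 4.3 Unknown constants and global convergence

Enumerate the guesses (K,r) with K and 1/r integers at least 2. Interleave the corresponding runs, giving the j-th run a fraction 2^{−j} of the calls. Discard a run if it attempts an undefined operation. Evaluate f at every Newton iterate and report the best point.

One fixed guess is valid when the start is close enough to x\*. So the function-value guarantees of Theorems 1 and 3 persist, with a constant-factor slowdown.

For convex f, also enumerate starting points, taking them from the subgradient method with step lengths 1/k. That sequence converges to x\*. The same rates then hold from any initial point, with constants depending on the instance.

## 5. Proof of Theorem 2

We combine the resisting oracle and chain constructions of Nemirovski and Yudin [NY] with a volume argument. The summation over scales is in the spirit of [PD].

Take the starting point to be 0 and count the output as a query. Put T = ⌊cℓ log ℓ⌋ + 1 with c = 10⁻⁷. Throughout, ℓ is sufficiently large. We first treat algorithms that make T distinct queries in the closed unit ball, and remove this restriction in Section 5.5.

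### 5.1 The hard functions

Let 𝔅 be the set of powers of two in [ℓ^{1/3}, ℓ^{2/3}]. Then |𝔅| ≥ (log ℓ)/4. For b ∈ 𝔅, put m_b = ⌊ℓ/(8b)⌋.

A point x = (u,v,w,ξ) has four orthogonal blocks.

- The block u has coordinates u_{b,k}, for b ∈ 𝔅 and 1 ≤ k ≤ m_b. Set u_{b,0} = 1, and ζ_{b,k}(u) = u_{b,k} − u_{b,k+1} for 0 ≤ k < m_b.
- The block v is a function from Ω = {1 + j/T : 0 ≤ j ≤ T} to ℝ^T. Inner products are averaged over z ∈ Ω. Let v̄ be the mean of v, and write zv for the function z ↦ z·v(z). The norm s(v) = ⟨v,zv⟩^{1/2} satisfies |v| ≤ s(v) ≤ √2|v|.
- The block w lies in ℝ^T.
- The block ξ holds the remaining coordinates. There are at least T of them, since d ≥ ℓ³.

Let e₁,…,e_T be the standard basis of ℝ^T. The adversary will choose indices π(t) ∈ {0,…,t−1}. They define

$$a_0=0,\qquad a_t=a_{\pi(t)}+e_t,\qquad \mu(y)=\frac1T\max_{0\le i\le T}\langle a_i,y\rangle.$$

A second sequence π′ defines a′_t and μ′ in the same way. Both μ and μ′ are nonnegative, convex and T^{−1/2}-Lipschitz. Put

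$$f(x)=|x|^2+s(v)\big(2+\mu'(w)\big)+\mu(\bar v)+\sum_{b\in\mathfrak B}\sum_{k=0}^{m_b-1}2^{-b-1}\big(|\zeta_{b,k}(u)|-s(v)\big)_+^2 .$$

We check its properties on the ball of radius 2, using Σ_b m_b2^{−b} = o(1).

*Convexity.* The function

$$\Psi(u,s)=s+\sum_{b,k}2^{-b-1}(|\zeta_{b,k}(u)|-s)_+^2$$

is jointly convex, and nondecreasing in s ≥ 0 when |u| ≤ 2. So Ψ(u,s(v)) is convex.

If p and q are nonnegative convex functions with Lipschitz constants L_p and L_q, then pq + L_pL_q|x|² is convex. This follows by multiplying their two convexity inequalities. Hence s(v)(1 + μ′(w)) + |x|²/2 is convex. It follows that f is 1-strongly convex. Its Lipschitz constant is bounded by an absolute constant.

*Membership in the class.* Let M = {v = 0}. On M, the function f is quadratic, with Hessian between 2I and 3I. This gives (A1) and (A2).

Monotonicity of Ψ gives f(x) − f(Px) ≥ |v|. So x\* ∈ M, and (A3) follows by convexity.

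For fixed v, the difference f(x) − f(Px) is O(|v|)-Lipschitz in the other blocks. Indeed, the derivative of ½(|ζ| − s)₊² − ½ζ² in ζ has absolute value at most s. Taking directional derivatives along M gives (A4) with exponent 1.

Finally, |x\*|² ≤ f(x\*) ≤ f(0) = o(1). So |x\*| ≤ r for small ε.

*The minimizer.* Its block u\* is nonnegative, since taking absolute values of the coordinates does not increase f|_M. Stationarity then gives 3u\*_{b,k} ≥ 2^{−b}u\*_{b,k−1}. Therefore u\*_{b,m_b} ≥ 2^{−2bm_b} ≥ 2^{−ℓ/4}. By strong convexity,

$$f(x)-f(x^*)\le\varepsilon\quad\Longrightarrow\quad u_{b,m_b}\ne0\ \text{ for all } b\in\mathfrak B. \tag{8}$$

### 5.2 The adversary

Write the t-th query as x_t = (u_t,v_t,w_t,ξ_t), and put s_t = s(v_t). The answers will have the form 2x_t + h_t, where h_t has zero ξ-block. We first arrange that

$$(u_t,v_t,w_t,0)=\sum_{i<t}c_{ti}h_i \tag{9}$$

for some coefficients c_{ti}.

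To do this, present the algorithm with f∘U, where the linear isometry U is built as the queries arrive. Before query t, U is defined on the span of the earlier queries and answers. Its range lies in the span of h₁,…,h_{t−1} and the first t − 1 coordinate vectors of the ξ-block. Map the component of the new query orthogonal to the current domain onto the t-th ξ-axis. This gives (9). Then extend U isometrically so that its range contains 2x_t + h_t, and return the preimage. At the end, extend U to all of ℝ^d.

We now define h_t. Inductively, v_t and w_t involve only e₁,…,e_{t−1}. Choose π(t) to maximize ⟨a_i,v̄_t⟩ over i < t, and π′(t) to maximize ⟨a′_i,w_t⟩ over i < t.

For i ≥ t, the vector a_i agrees in its first t − 1 coordinates with some a_j with j < t. The same holds for a′_i. So later choices do not change f(x_t), and a_t and a′_t attain the final maxima at x_t.

Put

$$\varphi_{b,k}(t)=\operatorname{sign}(\zeta_{b,k}(u_t))\,(|\zeta_{b,k}(u_t)|-s_t)_+\quad(k<m_b),\qquad\varphi_{b,m_b}(t)=0.$$

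For a suitable scalar α_t, the following formulas make 2x_t + h_t a subgradient at x_t:

$$h_t^v=\alpha_t\,zv_t+\frac{a_t}T,\qquad h_t^w=\frac{s_ta'_t}T,\qquad (h_t^u)_{b,k}=2^{-b}\big(\varphi_{b,k}(t)-\varphi_{b,k-1}(t)\big). \tag{10}$$

If v_t ≠ 0, replace μ and μ′ by their t-th linear pieces and differentiate the resulting minorant, which touches f at x_t. If v_t = 0, use the minorant f(Px) + ⟨a_t,v̄⟩/T and take α_t = 0.

The vector e_t first appears in h_t^v, so these blocks are linearly independent. Thus s_t = 0 forces every c_{ti} to vanish.

Define the strictly lower triangular T × T matrix

$$Y_{ti}=c_{ti}/s_t,$$

with a zero row when s_t = 0. Let σ₁ ≥ σ₂ ≥ … be its singular values. Below, D ranges over the powers of two with D ≥ ℓ^{1/3}/2, and

$$\Phi(D)=\#\{i:\sigma_i\ge2^{D/2}\}.$$

A large singular value records a near-cancellation among the normal parts of the answers. We show that T calls can produce only a limited amount of cancellation, while success requires it at every scale.

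### 5.3 What T calls can produce

**Lemma 7.** If s_t, s_i > 0, then |Y_{ti}| ≤ T²/(s_t s_i). Moreover, σ₁ ≤ 2^{5T} and

$$\sum_D D\,\Phi(D)\le32T. \tag{11}$$

*Proof.* Let E be the matrix with rows a_i/T, for 1 ≤ i ≤ T. Since e_t = a_t − a_{π(t)}, we have ‖E⁻¹‖ ≤ T√(2T) ≤ T². The same bound holds for the a′_i.

By (9) and (10), w_t = Σ_i c_{ti}s_i a′_i/T. As |w_t| ≤ 1, we get |c_{ti}|s_i ≤ T². This is the first assertion.

Extend each v_t to an ℝ^T-valued polynomial by the recursion

$$v_t(z)=\sum_{i<t}c_{ti}\big(\alpha_i\,z\,v_i(z)+a_i/T\big).$$

Let 𝒮₀ be the space of constant polynomials, and put 𝒮_t = 𝒮_{t−1} + ℝ·zv_t. Then v_t ∈ 𝒮_{t−1}.

We claim that the pointwise exterior product of *any number* of elements of 𝒮_t has degree at most t. Write each factor as an element of 𝒮_{t−1} plus a multiple of zv_t, and expand. Terms containing zv_t twice vanish. Each remaining term is 1 or z times a product of elements of 𝒮_{t−1}. The claim follows by induction.

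Let V(z) have rows v_t(z)/s_t, with a zero row when s_t = 0. By the claim, every exterior power ∧^j V(z) has degree at most T. Also V(0) = YE. For z ∈ Ω we have |v_t(z)|² ≤ (T+1)s_t², so ‖V(z)‖ ≤ 2T.

The Lagrange coefficients for extrapolating from Ω to 0 have absolute sum at most

$$\sum_{k=0}^T\frac{(2T)^T}{k!\,(T-k)!}=\frac{(4T)^T}{T!}\le16^T.$$

Consequently, for every j,

$$\sigma_1\cdots\sigma_j=\|{\wedge^j}Y\|\le16^T(2T)^jT^{2j}\le16^T\,T^{4j}. \tag{12}$$

Taking j = 1 gives σ₁ ≤ 2^{5T}.

Now let j count the singular values with log σ_i ≥ ℓ^{1/3}/4. Each of them is at least T⁸, so (12) gives Σ_{i≤j} log σ_i ≤ 8T. Only these singular values contribute to (11). Each contributes at most the sum of the D with D ≤ 2 log σ_i, which is at most 4 log σ_i. ∎

### 5.4 What success requires

**Lemma 8.** If some query satisfies f(x_t) − f(x\*) ≤ ε, then for every b ∈ 𝔅,

$$\frac{\ell}{16b}\le26\sum_{D\ge b/2}\Big(1+2\log\frac{4D}b\Big)\Phi(D). \tag{13}$$

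*Proof.* Fix b and drop it from the subscripts. Call (t,k) *active* if |ζ_k(u_t)| > s_t. By (8)–(10), some pair (t, m−1) is active.

*Step 1: a path of large entries.* If (t,k) is active and k ≥ 1, then

$$0\ne\zeta_k(u_t)=2^{-b}\sum_{i<t}c_{ti}\big(2\varphi_k(i)-\varphi_{k-1}(i)-\varphi_{k+1}(i)\big).$$

So s_t > 0, and there is an active pair (i,k′) with i < t and |k′ − k| ≤ 1 such that

$$|\zeta_k(u_t)|\le4T\,2^{-b}\,|c_{ti}|\,|\zeta_{k'}(u_i)|.$$

Start at index m − 1 and follow these predecessors until index 0 is reached. This must happen, because the times decrease. Discard the last pair.

We obtain times t₁ < … < t_N with N ≥ m − 1. The corresponding values λ_j of |ζ| satisfy 0 < s_{t_j} < λ_j ≤ 2. For j < N, put y_j = log|Y_{t_{j+1},t_j}|. Since 8T ≤ 2^{b/2},

$$y_j\ge\frac b2+\log\frac{\lambda_{j+1}}{s_{t_{j+1}}}+\log\frac2{\lambda_j}.$$

Both logarithms are nonnegative. Using Lemma 7 for the upper bound, and adding two consecutive inequalities, we get

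$$b/2\le y_j\le5T\quad(1\le j<N),\qquad \log(1/s_{t_j})\le y_{j-1}+y_j\quad(2\le j<N). \tag{14}$$

*Step 2: peaks give singular values.* Call j ∈ [2, N−2] a *peak* if y_{j−1} ≤ 2y_j and y_{j+1} ≤ 2y_j. Let I_D be the set of peaks with D ≤ y_j < 2D. By (14), for j ∈ I_D both s_{t_j} and s_{t_{j+1}} are at least 2^{−6D}.

Consider the submatrix of Y with rows t_{j+1} and columns t_j, for j ∈ I_D. It is triangular, with diagonal entries at least 2^D in absolute value. By Lemma 7 its entries are at most T²2^{12D} in absolute value, so its norm is at most 2^{13D}. As a submatrix of Y, it has at most Φ(D) singular values that are 2^{D/2} or larger. Taking its determinant gives

$$D|I_D|\le13D\,\Phi(D)+\tfrac12D|I_D|.$$

Hence |I_D| ≤ 26Φ(D).

*Step 3: counting peaks.* From an index in [2, N−2] that is not a peak, move to a neighbour whose y-value is more than twice as large, and repeat. By (14), there are at most log T moves.

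Every index farther than 2 + log T from both ends therefore reaches a peak. There are at least ℓ/(16b) such indices, since N ≥ ℓ/(8b) − 2 and ℓ/b ≥ ℓ^{1/3}.

A walk ending in I_D has at most log(4D/b) moves. So each member of I_D is reached from at most 1 + 2 log(4D/b) indices. Combining this with Step 2 proves (13). ∎

Suppose some query succeeds. Multiply (13) by b and sum over b ∈ 𝔅. For fixed D, write b = 2D·2^{−a} with a ≥ 0. Then

$$\sum_{b\le2D}b\Big(1+2\log\frac{4D}b\Big)\le2D\sum_{a\ge0}(2a+3)2^{-a}=20D.$$

By (11),

$$\frac{\ell\log\ell}{64}\le\frac{\ell\,|\mathfrak B|}{16}\le520\sum_DD\,\Phi(D)\le16640\,T.$$

This contradicts the choice of T.

### 5.5 Unrestricted queries

Keep f on the unit ball, and for |x| > 1 put

$$\tilde f(x)=|x|\,f(x/|x|)+C(|x|-1),$$

where C is a large absolute constant. The function λf(x/λ) + C(λ − 1) is jointly convex on {λ ≥ max(1,|x|)} and increasing in λ. Its minimum over λ is f̃(x). Thus f̃ is convex on ℝ^d, and it is semialgebraic.

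Let |x| > 1, y = x/|x| and g ∈ ∂f(y). Then

$$g+\big(f(y)-\langle g,y\rangle+C\big)y\in\partial\tilde f(x),\qquad \tilde f(x)\ge f(y).$$

So each query to f̃ is simulated by one query to f in the unit ball, at a point whose value is no larger. Repeated queries receive their earlier answers. Theorem 2 follows, with hard instance f̃∘U. ∎

## 6. Functions satisfying the assumptions

In each case below, (A1) and (A2) follow for large K from the smoothness of M and f|_M and from quadratic growth.

### 6.1 The class of Davis and Jiang

Their *typical* functions have quadratic growth and a smooth active manifold M. They satisfy strong (a)-regularity, which gives (A4) with exponent 1. They also satisfy (b_≤)-regularity, which gives

$$f(Px)\ge f(x)-\langle g,n(x)\rangle-o(|n(x)|).$$

At a local minimizer, an active manifold satisfies f(x) − f(Px) ≥ c|n(x)| for some c > 0 [DDJ, §2.4]. These two inequalities give (A3).

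### 6.2 Generic semialgebraic functions

If f₀ is locally Lipschitz and semialgebraic, then for almost every a the function f = f₀ + ⟨a,·⟩ is typical at each local minimizer [DJ, building on DIL and DDJ]. We verify (A5) with ω(t) = O(t^γ).

First, M is semialgebraic near x\*. Let y ∈ M be close to x\*. By (A4), every element of ∂f(y) has tangent part G(y). For each unit normal e, apply (A3) at y + te and let t ↓ 0. This yields g ∈ ∂f(y) with ⟨g,e⟩ ≥ 1/K. By separation, G(y) ∈ ∂f(y). Off M, all subgradients have norm at least 1/K. So near x\*,

$$M=\{x:\operatorname{dist}(0,\partial f(x))<1/(2K)\}.$$

The least valid modulus ω is therefore semialgebraic. It suffices to prove that it tends to 0, since it is then O(t^γ) for some γ > 0.

Suppose it does not. Curve selection gives a semialgebraic arc (x(t),g(t)) → (x\*,g₀), with g(t) ∈ ∂f(x(t)), along which the left side of (A5) is at least c|n| > 0. Put y = Px. The chain rule for semialgebraic Lipschitz functions [DDKL] states that (f∘x)′ = ⟨g,x′⟩ almost everywhere. With strong (a)-regularity, it gives

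$$(f(x)-f(y))'=\langle g,n'\rangle+O(|n|\,|y'|).$$

Near t = 0, each coordinate of n and y is monotone. Integrating gives f(x) − f(y) = ⟨g₀,n⟩ + o(|n|) = ⟨g,n⟩ + o(|n|), a contradiction.

### 6.3 Partly smooth convex functions

Let f be convex, with quadratic growth, and C³-partly smooth at a nondegenerate minimizer [Le]. Thus ∂f restricted to M is continuous at x\*, and ∂f(x\*) is a neighbourhood of 0 in the normal space.

For g ∈ ∂f(x) and g′ ∈ ∂f(Px), convexity gives

$$\langle g',n(x)\rangle\le f(x)-f(Px)\le\langle g,n(x)\rangle.$$

As x → x\*, we can choose g′ with ⟨g′,n(x)⟩ ≥ c|n(x)| for a fixed c > 0, which gives (A3). By upper semicontinuity of ∂f and its continuity along M, we can instead choose g′ within o(1) of g, which gives (A5).

Finally, let y = Px and let e be a unit tangent vector at y. For small t > 0,

$$f(y)+t\langle G(y),e\rangle+O(t^2)=f(P(y+te))\ge f(y)+t\langle g,e\rangle-O(t^2+|n(x)|).$$

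Take t = |n(x)|^{1/2}, or let t ↓ 0 if n(x) = 0. This gives (A4).
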